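# Oblivious transfer capacity and reversibility of noisy resources under free quantum communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rate at which two mistrustful parties, connected by a free noiseless quantum link, can securely convert one noisy resource into another. For finite-dimensional bipartite states $\rho$ and $\sigma$ with $\Delta(\sigma)>0$, the optimal rate is $\Delta(\rho)/\Delta(\sigma)$. Here $\Delta$ is a single-letter entropy, equal to $H(X|Y)+H(Y|X)$ for a classical correlation without redundant symbols. The same formula, optimized over the input distribution, holds when the resource is a classical-quantum channel. Security is composable and holds against malicious, computationally unbounded parties. Secure conversion is therefore asymptotically reversible, and we obtain the oblivious transfer capacity of every classical and classical-quantum channel in this model. For a nontrivial binary symmetric channel, it is the binary entropy of the crossover probability.

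## I. Introduction

Parties who distrust each other can gain security from noise. If the environment of a noisy channel is inaccessible to both Alice and Bob, they can perform tasks that are impossible over noiseless links, even quantum ones [1]. The central task is oblivious transfer (OT), which suffices for every secure two-party computation [2]. In its randomized form, Alice obtains two random $\ell$-bit strings $s_0,s_1$, and Bob obtains a random bit $c$ together with $s_c$. Two properties are required:

1. Alice learns nothing about $c$.
2. Bob learns nothing about $s_{1-c}$.

Thus a prescribed bipartite state has to be produced so that neither party gains more than its own share. The same can be asked of any bipartite state. The basic quantitative question is how many copies can be produced per use of a given resource.

Crépeau and Kilian [3] showed that a noisy channel yields OT. For commitment, Winter, Nascimento and Imai [4] found the capacity of classical channels and raised the case of a quantum side link. Hayashi and Warsi [5] found the commitment capacity of classical-quantum channels (cq-channels) for non-interactive and invertible protocols. For OT and general targets over a classical link, the published upper and lower bounds meet only in special cases, such as erasure channels [6], [7].

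Over a quantum link, commitment implies OT [8], [9]. The work closest to ours is that of Winkler and Wullschleger [10]. They showed that quantum protocols can violate the classical rate bounds by an arbitrarily large factor, and they proved a weaker bound that remains valid. Related limits appear in [11], [12]. Recent papers treat particular quantum channels [13] and non-interactive reductions [14].

We determine the optimal rate over a quantum link for every pair of states:
$$R(\rho\to\sigma)=\frac{\Delta(\rho)}{\Delta(\sigma)}. \tag{1}$$
Up to vanishing fractions, all states with $\Delta>0$, classical or quantum, are interconvertible without loss.

The converse is an entropy balance. The main work is the direct part. There we build a quantum memory that the two parties guard jointly, and whose cost is proportional to its size however often it is used. Inside it, the resource is distilled into maximally mixed qubits purified by the environment. These qubits then absorb the purifying system of the target.

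Several ingredients come from earlier work: computation on encrypted states [15], traps [16], the tolerance of a few corrupted lanes as in the watchlist technique [17], key recycling [18], and the splitting of a system by a random unitary as in state redistribution [19]. What is new is a memory in which each party can reuse its keys against the other, and its use to reach the exact rate.

Section II fixes notation, Section III states the main theorem, and Section IV evaluates it for typical resources. Section V proves the converse. Section VI derives the direct part from the shared memory, which Section VII constructs. Section VIII concludes.

## II. Preparation

### A. Notations and information quantities

All systems are finite-dimensional and logarithms are binary. We write $|Z|$ for the number of qubits of a register $Z$, and $\pi_Z$ for its maximally mixed state. For a cq-channel $\mathbf W=\{W_x\}$ with output system $B$, let $\mathbf W\times P=\sum_xP(x)|x\rangle\langle x|\otimes W_x$.

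Let $\psi_{ABE}$ purify $\rho_{AB}$, and define
$$\mathcal K_A(\rho)=\{\tau_{ABE}:\ \tau_{BE}=\psi_{BE},\ \tau_{AB}=\rho\},\qquad \chi_A(\rho)=\max_{\tau\in\mathcal K_A(\rho)}H(\tau),\qquad h_A(\rho)=H(\rho)-\chi_A(\rho).$$
Define $\chi_B$ and $h_B$ by exchanging $A$ and $B$. The *trusted noise* of $\rho$ is
$$\Delta(\rho)=h_A(\rho)+h_B(\rho). \tag{2}$$
It is computed by maximizing concave functions over sets given by semidefinite constraints.

By Uhlmann's theorem, each $\tau\in\mathcal K_A$ arises from an isometry $A\to AA_1$ that leaves $\rho$ unchanged once $A_1$ is discarded. So $A_1$ is something Alice can keep unnoticed. Since $AA_1BE$ is pure, $I(A_1;E)=H(A_1)=H(\tau)$.

Let $V_A,V_B$ be optimal isometries and $\phi=(V_A\otimes V_B)\psi$. Then
$$H(E|A_1)_\phi=h_A,\quad H(E|B_1)_\phi=h_B,\quad \phi_{AA_1B}=V_A\rho V_A^\dagger,\quad \phi_{ABB_1}=V_B\rho V_B^\dagger. \tag{3}$$
Weak monotonicity of the entropy gives $\Delta\ge0$.

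### B. Known results

For a subnormalized state $\omega$, we write $H_{\min}(Z|R)\ge h$ if $\omega_{ZR}\le I_Z\otimes\zeta_R$ with $\operatorname{Tr}\zeta\le2^{-h}$. This bound survives instruments on $R$, and unitaries on $Z$ controlled by their outcomes. Moving $a$ qubits from $Z$ to $R$ lowers $h$ by $a$.

**(P1) Decoupling [20].** If $H_{\min}(Z_1Z_2|R)\ge h$ and $U$ is a uniformly random Clifford unitary on $Z_1Z_2$, then
$$\mathbb E\,\big\|\operatorname{Tr}_{Z_2}U\omega U^\dagger-\pi_{Z_1}\otimes\omega_R\big\|_1\le2^{(|Z_1|-|Z_2|-h)/2}.$$

**(P2) Equipartition [21].** The state $\omega^{\otimes n}$ is $o(1)$-close to a state with $H_{\min}\ge nH(Z|R)_\omega-o(n)$.

**(P3) Universal compression [22].** For $r,\eta>0$ there is $c>0$ such that, for large $n$, some permutation-invariant projector $\Pi$ of rank at most $2^{n(r+\eta)}$ satisfies $\operatorname{Tr}\tau^{\otimes n}\Pi\ge1-2^{-cn}$ whenever $H(\tau)\le r$.

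**(P4) De Finetti reduction [23].** If $\omega$ is a permutation-invariant state on $(XY)^n$ with marginal $\theta_Y^{\otimes n}$, then $\omega\le\mathrm{poly}(n)\int\tau^{\otimes n}d\tau$, for a probability measure on the extensions $\tau_{XY}$ of $\theta_Y$.

**(P5) Koashi–Imoto decomposition [24].** The support of $\rho_A$ decomposes as $\bigoplus_aA'_a\otimes A''_a$, with $\rho=\bigoplus_ap_a\,\rho^a_{A'_aB}\otimes\omega^a_{A''_a}$. On this support, every channel on $A$ that fixes $\rho$ has its Kraus operators in $\mathcal A=\bigoplus_aI_{A'_a}\otimes\mathcal L(A''_a)$.

## III. Problem formulation

### A. General protocol description

The resource is either $n$ copies of a state $\rho_{AB}$, whose purifications are inaccessible, or $n$ uses of a cq-channel $\mathbf W$ from Alice to Bob. The parties may also exchange any finite number of qubits, in any finite number of rounds. As in [4], [5], we assume for channels:

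**(NR)** No $W_x$ is a convex combination of the others.

This loses no generality, since Alice can imitate a redundant input by a random choice among the others.

Security means statistical universal composability [9]. A protocol *$\varepsilon$-realizes* an ideal functionality if no distinguisher can tell the real execution from the ideal one with advantage greater than $\varepsilon$. This must hold when both parties are honest and, for a suitable simulator, when either party is corrupted. The distinguisher plays the corrupted party, supplies the honest party's inputs and sees its outputs. Distinguishers and simulators are quantum and computationally unbounded. Errors add under composition.

In every functionality, a corrupted party may abort, also after receiving its own output. The functionality $\sigma^{\otimes m}$ prepares this state and gives each party its share. The *commitment* functionality stores a string from one party and reveals it to the other when the first party asks.

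### B. Asymptotic analysis

Let $R(\rho\to\sigma)$ be the supremum of the rates $r$ such that $\sigma^{\otimes\lfloor rn\rfloor}$ can be $o(1)$-realized from $n$ copies of $\rho$. Define $R(\mathbf W\to\sigma)$ in the same way, and put $\Delta(\mathbf W)=\sup_P\Delta(\mathbf W\times P)$.

**Theorem 1.** Let $\Delta(\sigma)>0$. For every bipartite state $\rho$ and every cq-channel $\mathbf W$ satisfying (NR),
$$R(\rho\to\sigma)=\frac{\Delta(\rho)}{\Delta(\sigma)},\qquad R(\mathbf W\to\sigma)=\frac{\Delta(\mathbf W)}{\Delta(\sigma)}.$$

In particular, $R(\rho\to\sigma)R(\sigma\to\rho)=1$ whenever both states have positive trusted noise. With $\mathsf X$ standing for $\rho$ or $\mathbf W$, the theorem consists of two inequalities:
$$R(\mathsf X\to\sigma)\le\Delta(\mathsf X)/\Delta(\sigma), \tag{4}$$
$$R(\mathsf X\to\sigma)\ge\Delta(\mathsf X)/\Delta(\sigma). \tag{5}$$

## IV. Typical resources

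### A. Calculation of the trusted noise

**Lemma 1.** If the states $W_x$ are distinct, then $h_A(\mathbf W\times P)=H(B|X)$.

*Proof.* Take $\psi=\sum_x\sqrt{P(x)}\,|x\rangle_A|x\rangle_{X}|W_x\rangle_{BF}$ with $E=XF$, and let $\tau\in\mathcal K_A$. Measuring $A$ and $X$ gives variables $\hat X$ and $X$, both with distribution $P$, such that $W_{\hat X}=\mathbb E[W_X|\hat X]$. Strict convexity of $W\mapsto\operatorname{Tr}W^2$ forces $\hat X=X$.

Hence $\tau$ is supported on the span of the vectors $|x\rangle|x\rangle|W_x\rangle$ and has diagonal $P$ in this basis. So $H(\tau)\le H(X)$, with equality when Alice copies $x$. ∎

Call a classical correlation *reduced* if no two symbols of one party induce the same conditional distribution on the other. Merging such symbols can be undone by local sampling, so it changes no rate. Applying Lemma 1 to both sides of a reduced correlation gives
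$$\Delta(P_{XY})=H(X|Y)+H(Y|X). \tag{6}$$
In particular, randomized OT of $\ell$-bit strings has $\Delta=\ell+1$. It is equivalent to OT with chosen inputs [8].

### B. Oblivious transfer capacity

**Corollary 1.** Over a free quantum link, the optimal number of OTs of $\ell$-bit strings per use of a resource $\mathsf X$ is $\Delta(\mathsf X)/(\ell+1)$, in either direction.

**Example 1.** Consider a classical channel that satisfies (NR) and has no two proportional output columns. Its bit-OT capacity is
$$\tfrac12\max_P\,[H(X|Y)+H(Y|X)].$$
For the binary symmetric channel with $0<p<1/2$, this is the binary entropy $h_2(p)$. Over a classical link, the rate is at most $1-h_2(p)$ [6], [10].

**Example 2.** Suppose the outputs $W_x$ span $B$ and only scalars commute with all of them. For $P$ of full support, (P5) gives $\chi_B=0$, so $\Delta=H(X)+2H(B|X)$. The bit-OT capacity is $\frac12\log\sum_x4^{H(W_x)}$. Any two distinct non-orthogonal pure states give $1/2$.

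**Example 3.** OT of $\ell$-bit strings converts into OT of $\ell'$-bit strings at rate exactly $(\ell+1)/(\ell'+1)$. The classical bound is $\min\{1,\ell/\ell'\}$ [10].

## V. Converse part

### A. Proof of (4)

Inequality (4) follows from the next statement.

**Theorem 2.** If $\sigma^{\otimes m}$ is $\varepsilon$-realized from $n$ uses of $\mathsf X$, then
$$m\,(\Delta(\sigma)-f(\varepsilon))\le n\Delta(\mathsf X)+O(1).$$
Here $f$ depends only on $\sigma$, and $f(\varepsilon)\to0$ as $\varepsilon\to0$.

*Proof.* Let both parties run the protocol isometrically, after setting aside the registers $A_1$ and $B_1$ of (3) from every copy. Neither party can notice that the other does so. We have
$$H(E^n|A_1^n)+H(E^n|B_1^n)\le n\Delta(\mathsf X). \tag{7}$$
For a state, this is (3).

For a channel, Alice makes two copies of each input and sets one aside as $A_1$. Bob uses the isometry $V_B$ for $\mathbf W\times\bar P$, where $\bar P$ is the input distribution of the honest execution averaged over the uses. His operation fixes every $W_x$ that occurs. The marginals on $E_iA_{1,i}$ and $E_iB_{1,i}$ are linear in the distribution of the $i$th input. Subadditivity and concavity of the conditional entropy, together with Lemma 1, give (7).

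At the end, let $O$ be the pair of output registers, set to a fixed state upon abort. Let $R_A\supseteq A_1^n$ and $R_B\supseteq B_1^n$ be everything else that the parties hold. The state on $OR_AR_BE^n$ is pure, so
$$H(O|R_A)+H(O|R_B)=H(E^n|R_A)+H(E^n|R_B)\le n\Delta(\mathsf X). \tag{8}$$

Now use security against the isometric Alice. Her simulator aborts with probability $O(\varepsilon)$. So the state on $OR_A$ is $O(\varepsilon)$-close to $(\mathcal S\otimes\mathrm{id})(\sigma^{\otimes m})$, for a channel $\mathcal S$ acting on Alice's share. Apply a dilation of $\mathcal S$ to a purification of $\sigma^{\otimes m}$, with purifying system $\tilde E^m$. Let $R'\supseteq R_A$ consist of all outputs of the dilation except Alice's part of $O$. In this state,
$$H(O|R_A)\ge H(O|R')=mH(\sigma)-H(O\tilde E^m)\ge mH(\sigma)-\sum_{i=1}^mH(\tau_i),$$
where $\tau_i$ is the marginal on the $i$th triple $AB\tilde E$.

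Each $\tau_i$ has the correct marginal on $B\tilde E$. By correctness, its marginal on $AB$ is $O(\varepsilon)$-close to $\sigma$. Compactness gives $H(\tau_i)\le\chi_A(\sigma)+o_\varepsilon(1)$. By the Alicki–Fannes inequality, the real state therefore satisfies
$$H(O|R_A)\ge m\,(h_A(\sigma)-o_\varepsilon(1))-O(1).$$
Adding the same bound for Bob and using (8) completes the proof. ∎

### B. Relation to existing converse arguments

The converses in [4], [5] show that the message can be estimated from the channel inputs and the transcript. Those in [10], [11] purify the protocol and bound what the environment contributes. We also purify, but the identity in (8) charges the uncertainties of both parties to a single budget, which makes the bound tight. Only undetectable attacks are used, so malicious behavior causes no further loss of rate.

## VI. Direct part

### A. Formulation of the shared memory

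Assume $\Delta(\rho)>0$. In the channel case, fix $P$ such that $\rho=\mathbf W\times P$ has $\Delta(\rho)>0$.

**Proposition 1.** There is a constant $c_0$, depending only on the resource, with the following property. For every $\varepsilon>0$ and all large $\ell$, a commitment to $\ell$ bits, in either direction, can be $\varepsilon$-realized from $c_0\ell$ uses.

The proof is in Appendix A. Commitments also provide public coins: one party commits to a random string, the other announces a random string, and the two are added.

**Definition 1.** The *shared memory* $\mathsf M(b,N,K,w)$ stores $b$ *lanes* of $N$ qubits and runs for $K$ *ticks*. Odd ticks belong to Alice and even ticks to Bob.

- The instruction for tick $j$ consists of a set $C_j\subseteq\{1,\dots,N\}$ and, for each lane, a Clifford unitary on the qubits outside $C_j$.
- The memory applies these unitaries, hands the qubits $C_j$ of all lanes to the owner of the tick, and takes back as many qubits in exchange. The first tick loads the memory, with $C_1=\{1,\dots,N\}$.
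- Instructions are public. They may depend on messages between the parties, provided that instruction $j$ is fixed before tick $j-2$ ends.
- A corrupted party may adaptively declare up to $w$ lanes *corrupted*, and may act on these lanes arbitrarily at any time.

By inserting idle ticks, the parties can deposit registers, release them and apply Clifford unitaries in any adaptive order, using $O(1)$ ticks per operation.

**Theorem 3.** There is a constant $c_1$, depending only on the resource, with the following property. Fix $K$ and $\varepsilon>0$. For all large $b$, and then all large $N$, the memory $\mathsf M(b,N,K,2Kb^{3/4})$ can be $\varepsilon$-realized from $c_1bN$ uses.

It is essential that $c_1$ does not depend on $K$.

### B. Tests and a purification of the target

Fix an informationally complete measurement on $AB$. The *state test* applies it to $\lceil\sqrt n\rceil$ uniformly chosen positions out of $n$. It accepts if the empirical distribution is within $\nu$ of the distribution given by $\rho$.

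**Lemma 2.** For every neighborhood $\mathcal O$ of $\mathcal K_A(\rho)$ there is $\nu>0$ such that the following holds. Let $\omega$ be a state on $(ABE)^n$ with marginal $\psi_{BE}^{\otimes n}$. Let $\Pi$ be a permutation-invariant projector on $n'$ uniformly chosen untested positions, with $\operatorname{Tr}\tau^{\otimes n'}\Pi\ge1-2^{-cn}$ for all $\tau\in\mathcal O$ and some fixed $c>0$. Then the probability that the test accepts and $\Pi$ fails is $o(1)$, uniformly in $\omega$.

*Proof.* Symmetrizing $\omega$ does not change this probability. By (P4), it suffices to bound it superpolynomially for $\omega=\tau^{\otimes n}$ with $\tau_{BE}=\psi_{BE}$. If $\tau\in\mathcal O$, the assumption on $\Pi$ applies. Otherwise, by compactness, the outcome distribution of $\tau_{AB}$ is more than $2\nu$ away from that of $\rho$, for a suitable $\nu$. The test then accepts with probability $2^{-\Omega(\sqrt n)}$. ∎

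For channels we also use the test of [5]. By (NR) and hyperplane separation, there are Hermitian operators $\Xi_x$ with $\operatorname{Tr}W_x\Xi_x=0$ and $\operatorname{Tr}W_{x'}\Xi_x\le-1$ for $x'\ne x$. In the *input test* for a claimed input $\hat x^\ell$, Bob measures $\Xi_{\hat x_i}$ on the $i$th output. He accepts if the outcomes sum to at least $-\delta\ell/2$. By Chebyshev's inequality, except with probability $o(1)$, he accepts the true input and rejects a claim at Hamming distance more than $\delta\ell$ from it.

**Lemma 3.** Let $0<\eta<1$. For large $m$ there is a pure state $\Psi_{\hat A\hat BG}$ on $O(m)$ qubits, with $A^m\subseteq\hat A$ and $B^m\subseteq\hat B$, such that:

- $\Psi_{A^mB^m}=\sigma^{\otimes m}$ and $|G|\le m(\Delta(\sigma)/2+\eta)+2$.
- $\Psi_{\hat AB^m}$ is $o(1)$-close to $(\mathcal S_A\otimes\mathrm{id})(\sigma^{\otimes m})$ for a channel $\mathcal S_A$, and likewise with the parties exchanged.

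*Proof.* Take $\phi^{\otimes m}$ from (3) for the state $\sigma$. Embed $E^m$ in $d'=m\lceil\log\dim E+1\rceil$ qubits and apply a random Clifford unitary. Split the result into $E_AE_BG$, where
$$|E_A|=\Big\lfloor\frac{d'-m(h_B(\sigma)+\eta)}2\Big\rfloor,\qquad |E_B|=\Big\lfloor\frac{d'-m(h_A(\sigma)+\eta)}2\Big\rfloor .$$
By purity, $H(E|AA_1B)=-H(E|B_1)=-h_B(\sigma)$. So (P1) and (P2) show that $E_A$ is nearly maximally mixed and independent of $(AA_1B)^m$. The symmetric statement holds for $E_B$, and some unitary achieves both.

Put $\hat A=A^mA_1^mE_A$ and $\hat B=B^mB_1^mE_B$. By (3), we can let $\mathcal S_A$ apply $V_A^{\otimes m}$ and append $\pi_{E_A}$. ∎

### C. Proof of (5)

Fix a small $\eta>0$ and integers $L,T$. The protocol processes $L$ *batches* in the same memory, using $K=O(LT)$ ticks. Put $w=2Kb^{3/4}$.

By the quantum Gilbert–Varshamov bound [25], there are qubit codes of length $b$ and distance greater than $4w$ that encode $\kappa$ qubits, with $\kappa/b\to1$. Let $\mathrm{Enc}$ encode $\kappa$ copies of $\Psi$ across the lanes, applying the code separately to each qubit of $\Psi$.

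**Step 1: Protocol for one batch.** Embed $A$ and $B$ in qubit registers.

1. The parties deposit $n$ copies of $\rho$ in each lane. In the channel case, Alice sends inputs drawn from $P$ and deposits them, and Bob deposits the outputs.

2. In each lane, public coins select two disjoint samples of size $\lceil\sqrt n\rceil$. One is released to each party, who applies the state test and aborts on failure. In the channel case, Bob instead measures the deposited symbols, checks that their empirical distribution is within $\delta$ of $P$, and applies the input test.

3. In each lane, let $Z=Z_AZ_BM$ be the remaining register. It has $d$ qubits, and
$$|Z_B|=\Big\lceil\frac{d-n(h_A(\rho)-\eta)}2\Big\rceil,\qquad |Z_A|=\Big\lceil\frac{d-n(h_B(\rho)-\eta)}2\Big\rceil .$$
A random Clifford unitary chosen by Alice is applied to $Z$, and $Z_A$ is released to her. Then one chosen by Bob is applied to $Z_BM$, and $Z_B$ is released to him. The choices are independent across lanes.

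4. Bob secretly draws $a^*$ uniformly from $\{1,\dots,T\}$. In each round $a=1,\dots,a^*$, Alice deposits $\mathrm{Enc}(\Psi^{\otimes\kappa})$, and Bob then announces whether $a=a^*$. If not, the deposit is released to him. He projects it onto $\mathrm{Enc}(\Psi^{\otimes\kappa})$ and aborts on failure.

5. In each lane, identify $M$ and the share of $G$ with the field $\mathbb F_{2^{|M|}}$. Apply the Clifford unitary $|u,v\rangle\mapsto|u+v,\,u+\alpha v\rangle$, for a fixed $\alpha\ne0,1$. Alice receives the first half and the shares of $\hat A$. Bob receives the second half and the shares of $\hat B$. Each party corrects errors, decodes and keeps its share of $\sigma^{\otimes m\kappa}$.

The parties output their shares after the last batch. We have $|M|\ge n(\Delta(\rho)/2-\eta)-2$. So we may take
$$m=\Big\lfloor\frac{n(\Delta(\rho)/2-\eta)-4}{\Delta(\sigma)/2+\eta}\Big\rfloor$$
and pad $G$ to the size of $M$. The lane size is $N\le c_2n$, where $c_2$ depends only on $\rho$ and $\sigma$.

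When both parties are honest, the output is correct up to $o(1)$. We now treat a corrupted Alice, and indicate where the argument differs for Bob.

**Step 2: Entropy after the test.** Fix a lane, and consider the branch in which it is uncorrupted and Bob's test accepts. Let $E'$ be the environment of the $n'$ untested copies. Let $R$ purify $ZE'$ and include the distinguisher and all other lanes. We claim that, on average over the samples, this branch is $o(1)$-close to one with
$$H_{\min}(Z|R)\ge n(h_A(\rho)-\eta/2). \tag{9}$$

For a state resource, apply Lemma 2 with $\mathcal O=\{\tau:H(\tau)<\chi_A+\eta/8\}$. Take $\Pi$ from (P3), with rank at most $2^{n'(\chi_A+\eta/4)}$. The branch vector $\omega$ is then close to $\Pi\omega$. It is therefore close to $\Pi_R\omega$, where $\Pi_R$ projects onto the support of $\Pi\omega$ on $R$. The rank of $\Pi_R$ is at most that of $\Pi$.

Moreover, $\omega_{E'}\le\psi_E^{\otimes n'}$. After a typical projection on $E'$, the marginal on $E'$ has norm at most $2^{-n'(H(\rho)-\eta/8)}$. By purity, the marginal on $ZR$ is at most $2^{-n'(H(\rho)-\eta/8)}I_Z\otimes\Pi_R$. This gives (9). The same argument with $h_B$ covers a corrupted Bob, also in the channel case.

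For a corrupted Alice in the channel case, include the true input $x^n$ in $R$. Classical sampling shows that, except with probability $o(1)$, acceptance has two consequences. The type of $x^n$ is within $O(\delta)$ of $P$, and her deposit is supported on strings within distance $2\delta n$ of $x^n$.

Given $x^n$, the untested outputs are independent of the deposit and of the distinguisher. They are close to a state with min-entropy $n(H(B|X)-O(\delta))$. Appending a register confined to a Hamming ball costs at most the logarithm of the size of the ball. For small $\delta$, Lemma 1 gives (9).

**Step 3: The register $M$ is private.** Whatever unitary Alice chooses, (9) implies
$$H_{\min}(Z_BM|RZ_A)\ge n(h_A-\eta/2)-|Z_A|.$$
Apply (P1) to Bob's unitary. The exponent satisfies
$$|M|-|Z_B|+|Z_A|-n(h_A-\eta/2)=d-2|Z_B|-n(h_A-\eta/2)\le-n\eta/2 .$$
So $M$ is nearly maximally mixed and independent of $RZ_A$.

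Against a corrupted Bob, apply (P1) to Alice's unitary, with exponent $d-2|Z_A|-n(h_B-\eta/2)\le-n\eta/2$. Then $Z_BM$ is nearly maximally mixed and independent of $R$. Hence $M$ is nearly maximally mixed and independent of $RZ_B$, whatever unitary he chooses.

Treat the $b$ lanes one after another. At a total cost $o(1)$, we may assume that the registers $M$ of all lanes uncorrupted so far are maximally mixed. They are then independent of one another, of the remaining memory and of the distinguisher.

**Step 4: The last deposit is correct.** Let $\mathcal B$ be the span of the vectors $P_e\,\mathrm{Enc}(\Psi^{\otimes\kappa})$, where $P_e$ ranges over the Pauli operators acting on at most $w$ lanes. A component of the deposit orthogonal to $\mathcal B$ contributes nothing to Bob's acceptance amplitude, whatever Alice does to the corrupted lanes.

Let $q_a$ be the probability, given $a^*\ge a$, that round $a$ is reached and a measurement would find the deposit outside $\mathcal B$. An execution that tests every round aborts in round $a$ with probability at least $q_a$. Hence $\sum_aq_a\le1$.

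Since $a^*$ is uniform, up to an error $O(T^{-1/2})$ the state at the announcement of round $a^*$ has the form
$$\sum_eP_e\,\mathrm{Enc}(\Psi^{\otimes\kappa})\otimes\xi_e. \tag{10}$$
When Bob is the corrupted party, (10) holds exactly.

**Step 5: Simulation.** The simulator runs the resource, the memory and the honest party internally. At the announcement of round $a^*$, it replaces the logical content $\Psi^{\otimes\kappa}$ in (10). This is possible because the code corrects errors on $w$ lanes.

In the new content, each copy of $\hat A$ is obtained by applying $\mathcal S_A$ to the simulator's share of an ideal $\sigma^{\otimes m}$. The registers $\hat B$ and $G$ are set to $|0\rangle$. The simulator then continues, and aborts exactly when the simulated honest party does.

To analyze this, fix the final set $F$ of corrupted lanes. In a lane outside $F$, the register $M$ is maximally mixed and independent of the rest. Tracing out one half of $|u+v,u+\alpha v\rangle$ dephases $v$, and averaging over $u$ makes the other half uniform. (This is the threshold scheme of [26].) So Alice's half is maximally mixed and independent, and this lane's share of $G$ is effectively traced out.

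By (10), the final state depends on the encoded $G$ only through marginals on $F$ together with the supports of two errors $P_e,P_{e'}$. These cover at most $3w$ lanes, so they carry no information about the logical $G$. The errors on the encoded $\hat B$ act on at most $2w$ lanes. They reveal nothing about the logical $\hat B$, and Bob corrects them.

The real and ideal executions therefore apply the same operation, to $\Psi_{\hat AB^m}^{\otimes\kappa}$ in one case and to $[(\mathcal S_A\otimes\mathrm{id})(\sigma^{\otimes m})]^{\otimes\kappa}$ in the other. By Lemma 3, these states are $o(1)$-close. The argument for a corrupted Bob is symmetric.

**Step 6: Rate.** By Theorem 3, the protocol consumes at most $(L+c_1c_2)bn+o(n)$ uses, including the coins. It produces $L\kappa m$ copies of $\sigma$. As $n\to\infty$, its rate is at least
$$\frac L{L+c_1c_2}\cdot\frac\kappa b\cdot\frac{\Delta(\rho)-2\eta}{\Delta(\sigma)+2\eta},$$
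and its error is $O(LT^{-1/2})+\varepsilon+o(1)$.

Choose $\eta$ and $\varepsilon$ small. Then choose $L$, $T$, $b$ and $n$ large, in this order. A diagonal argument gives (5), after taking the supremum over $P$ in the channel case. ∎

## VII. Proof of Theorem 3

The stored qubits travel back and forth under one-time pads of both parties. Each party checks the other by means of traps. Passing the check confines the attack to a few lanes, and a short fresh key then suffices to renew the whole pad.

**Step 1: Keys.** Put $t=\lceil b^{1/3}\rceil$ and $w_0=\lfloor b^{3/4}\rfloor$. Choose a binary $b\times r$ matrix $\Gamma$ in which any $Kt+2w_0$ rows are linearly independent. A greedy choice achieves $r=O(Kb^{3/4}\log b)$, so $Kr\le b$ for large $b$.

The owner of tick $j$ holds a key $k_j=(k_{j,i})_{i\le b}\in(\mathbb F_2^{2N})^b$. The keys $k_1$ and $k_2$ are uniform, and
$$k_{j+2}=k_j+\Gamma z_j,\qquad z_j\text{ uniform in }(\mathbb F_2^{2N})^r. \tag{11}$$

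A party's *key box* is the functionality that gives it these keys and lets it open up to $2Kt$ entries $k_{j,i}$ to the other party. A corrupted owner may choose all its entries arbitrarily at the start, but is then bound to them.

**Lemma 4.** For large $N$, a key box can be realized with arbitrarily small error from commitments of total length at most $9(b+Kr)N$. The number of commitments does not depend on $N$.

The proof is in Appendix B.

At the start, the owner of each tick $j$ also commits to a list $S_j$ of $t$ independent uniform lanes, padded to $\lceil\sqrt N\rceil$ bits. By Proposition 1, the total cost is at most $c_1bN$ with $c_1=40c_0$. From now on, we treat the key boxes and the commitments as ideal.

**Step 2: Protocol.** Let $U_j$ be the product of the Clifford unitaries of tick $j$. Let $Q_j$ be the Pauli operator that $k_j$ specifies on the qubits outside $C_{j+1}$. Put $Q_j'=U_{j+1}Q_jU_{j+1}^\dagger$, with $Q_j=Q'_j=I$ for $j\le0$. Define
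$$\Lambda_j=\text{the factor of }Q_jU_jQ'_{j-2}\text{ on the qubits outside }C_j .$$
This is a product over lanes, and its $i$th factor is determined by $k_{j,i}$ and $k_{j-2,i}$.

At tick $j$, the owner holds the $bN$ qubits and proceeds as follows.

- **(a)** Apply $Q'_{j-2}$, which removes the owner's previous pad.
- **(b)** If $j\ge3$, open $S_{j-2}$. For these lanes, have the other party open the keys that determine $\Lambda_{j-1}$. Undo $\Lambda_{j-1}$ on the returned traps, and abort unless all EPR pairs are intact. Apply $\Lambda_{j-1}$ to the qubits set aside at tick $j-2$, and put them back.
- **(c)** Apply $U_j$ and exchange the qubits $C_j$.
- **(d)** In the lanes $S_j$, set aside the qubits outside $C_{j+1}$. Replace them by *traps*, which are halves of EPR pairs.
- **(e)** Apply $Q_j$ and send the $bN$ qubits.

Suppose both parties are honest. Consecutive lists are disjoint except with probability $Kt^2/b$. In that case all checks pass, because $Q'_{j-2}\Lambda_{j-1}Q_{j-2}$ equals $\Lambda_{j-1}$ up to a phase.

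By induction, apart from the other party's traps, the owner holds the ideal memory under the pad $Q_{j-1}$ after (b). This pad is trivial on $C_j$, so (c) executes the instruction correctly.

**Step 3: Simulator.** Let Alice be corrupted. The other case is the same, except that the honest party loads the memory. The simulator learns her keys and lists at the start. Let $J$ be the union of her lists, so that $|J|\le Kt$.

Bob's keys are opened only on $J$, and we give all these entries to the distinguisher at the start. By the choice of $\Gamma$, they are independent and uniform. Bob's lists are independent of $J$, so we may draw them from $J^c$ at a cost $K^2t^2/b$.

The simulator corrupts the lanes $J$. At tick 1, it strips Alice's pad from what she sends and loads the memory. For each later tick $j+1$ of hers, let $\mathcal Z$ denote the qubits outside $C_{j+1}$ in the lanes $J^c$. The simulator does the following.

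- It takes from the memory the qubits $C_{j+1}$ and the lanes $J$, undoing $U_{j+1}$ on the latter. It applies the pads that these qubits would carry. It sends them to her, with halves of EPR pairs in place of $\mathcal Z$.
- When she returns the register, it undoes $\Lambda_{j+1}$ on $\mathcal Z$ and measures in the Bell basis. This yields a Pauli error $P_e$.
- It draws $S_j$ and carries out the openings of (b). It aborts if she does not open, if $e$ is nontrivial on a lane of $S_j$, or if $e$ is nontrivial on more than $w_0$ lanes.
- Otherwise, it corrupts the lanes affected by $e$ and applies $U_{j+1}P_eU_{j+1}^\dagger$ to them. It strips the pads from the other returned qubits and puts them into the memory.

At most $K(t+w_0)\le2Kb^{3/4}$ lanes are corrupted in total.

**Step 4: Indistinguishability and key recycling.** We prove the following by induction over Bob's ticks $j$. Just before (d), the real joint state of the distinguisher and the stored qubits is close to the simulated one, with Alice's pad applied. Moreover, it is independent of the uniform key $k=k_j|_{J^c}$. This holds at Bob's first tick.

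Let $\xi$ purify this state. Until the register returns, the distinguisher applies an isometry, which we expand as
$$\sum_e\Lambda_{j+1}P_e\otimes\Theta_e,\qquad\sum_e\Theta_e^\dagger\Theta_e=I .$$
Here $P_e$ runs over the Pauli operators on $\mathcal Z$, and $\Lambda_{j+1}$ is restricted to $\mathcal Z$. The operators $\Theta_e$ act on all other systems available to her, and absorb the known pads on $J$. Put $\gamma_e=(\Lambda_{j+1}P_e\otimes\Theta_e)\xi$, so that $\sum_e\|\gamma_e\|^2=1$.

Alice is bound to her keys, so we may evaluate Bob's check at the moment of return. His pad multiplies the term $e$ by $(-1)^{\langle e,k\rangle}$, where $\langle\cdot,\cdot\rangle$ is the symplectic form. His traps annihilate the term unless $e$ is trivial on $S_j$. The accepted vector is therefore, up to a phase,
$$\sum_{e:\ e|_{S_j}=0}(-1)^{\langle e,k\rangle}\gamma_e. \tag{12}$$

Call $e$ *light* if it affects at most $w_0$ lanes. Averaged over $k$ and $S_j$, the squared norm of the remaining part of (12) is
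$$\sum_{e\text{ not light}}\Pr[e|_{S_j}=0]\,\|\gamma_e\|^2\le(1-w_0/b)^t=:\beta .$$
We drop this part, at a cost $O(\sqrt\beta)$.

Let $k'=k_{j+2}|_{J^c}$ be Bob's next key. By (11), conditioned on the keys on $J$, it is uniform, and $k=k'+c$ with $c$ independent of $k'$. By the choice of $\Gamma$, the vector $c$ is uniform on any $2w_0$ lanes. For light $e$ and $e'$, it follows that
$$\mathbb E_c(-1)^{\langle e+e',\,k'+c\rangle}=\delta_{e,e'}.$$
Hence, for every value of $k'$, the accepted state is
$$\sum_{e\text{ light},\ e|_{S_j}=0}|\gamma_e\rangle\langle\gamma_e| .$$
This state does not depend on $k'$. It is exactly what the simulator produces, since its Bell measurement implements the instrument $\{\Theta_e\}$.

In the abort branch, only the distinguisher's marginal matters. It equals the total marginal minus the accepted one. The totals agree, because in both executions the qubits $\mathcal Z$ are maximally mixed and independent of her other systems. This completes the induction step.

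The overall error is $O(K^2t^2/b+K\sqrt\beta)$. It tends to zero as $b\to\infty$, because $t^2/b\to0$ and $tw_0/b\to\infty$. ∎

## VIII. Conclusion

Over a free quantum link, the single number $\Delta$ determines the asymptotic value of a bipartite state for secure two-party sampling. It also gives the OT capacity of every classical and classical-quantum channel, against malicious parties.

Our protocols and simulators are not computationally efficient, and we have not optimized the decay of the error. We have not treated channels with quantum inputs, or targets that take inputs and are not equivalent to a sampling task. The converse also holds over a classical link, but the direct part uses quantum communication in an essential way.

## Appendix A. Proof of Proposition 1

**Step 1: A non-orthogonal ensemble.** We first arrange that one party can hand the other a state $W_x$, for a random symbol $x$, such that $H(X|Y)>0$. Here $Y$ is the receiver's system.

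For a channel, draw $x$ from $P$. Suppose that $H(X|Y)=0$, so that the outputs are mutually orthogonal. Bob could then measure $x$ and replace his share by a fresh one, giving $\chi_B\ge H(X)+2H(B|X)$. With Lemma 1, this implies $\Delta(\rho)=0$, a contradiction.

For a state, $I(A;E)+I(B;E)=2H(\rho)$. Since $\Delta(\rho)>0$, we may assume by symmetry that $I(A;E)>\chi_A$. With the notation of (P5), put
$$\mathcal N=\bigoplus_a\rho^a_{A_a'}\otimes\mathcal L(A_a'').$$
Suppose that $\psi_{AE}\in\mathcal N\otimes\mathcal L(E)$. Then $I(A;E)=I(aA'';E)$. This is at most $\chi_A$, because Alice can keep $a$ and $A''_a$ unnoticed by substituting a fresh $\omega^a$. We again have a contradiction.

By linear duality, there are operators $V$ on $A$ and $V'$ on $E$ such that
$$\operatorname{Tr}(V\mathcal N)=\{0\},\qquad\langle\psi|V\otimes V'|\psi\rangle\ne0 .$$
After rescaling $V$ and enlarging $A$, we may take $V$ to be unitary. Since $\mathcal A\rho_A\mathcal A\subseteq\mathcal N$, the first condition gives $V\mathcal A\psi\perp\mathcal A\psi$. The second shows that $W_0=\rho$ and $W_1=V\rho V^\dagger$ are not orthogonal.

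Alice draws a uniform bit $x$, applies $V^x$ to her share and sends the share to Bob. He then holds $W_x$, and $H(X|Y)>0$.

**Step 2: Commitment by Alice.** Alice hands over $W_{x^\ell}$ as above. She sends a syndrome $s(x^\ell)$, chosen so that distinct strings with the same syndrome are at distance more than $3\delta\ell$. For small $\delta$, greedy coloring achieves this with fewer than $\ell H(X|Y)/2$ bits.

She also sends her message masked by a hash of $x^\ell$, of length $\lfloor\ell H(X|Y)/4\rfloor$. By (P2) and leftover hashing [21], some fixed hash function has an output that is $o(1)$-close to uniform and independent of $Y^\ell$ and the syndrome.

To open, she reveals $x^\ell$, and Bob checks the syndrome. In the channel case, he applies the input test. In the state case, he undoes each $V^{x_i}$ and applies the state test.

*Corrupted Bob.* The simulator prepares a purification of $Y^\ell$ and the syndrome, and sends a uniform string as the masked message. When it learns the message, it knows the required hash value. By Uhlmann's theorem, it can transform its purifying system into one for that hash value, up to an average error $o(1)$. It then measures $x^\ell$.

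*Corrupted Alice, channel case.* The simulator sees the true input. It extracts the unique string within distance $\delta\ell$ that has the announced syndrome, if there is one. The input test rejects any other opening, except with probability $o(1)$.

*Corrupted Alice, state case.* The simulator holds $E^\ell$ and chooses Bob's sample in advance. On each untested copy of $ABE$, consider the measurement that distinguishes $\mathcal A\psi$, $V\mathcal A\psi$ and their joint complement. Let $\Pi_x$ project onto the outcome strings that differ from $x=x^\ell$ in at most $\delta\ell$ untested positions.

For strings with the announced syndrome, these projectors are mutually orthogonal. The simulator measures them and commits to the corresponding message. It opens the commitment only if Alice later reveals the same string and passes the test.

By (P5), all states in $\mathcal K_A$ are supported on $\mathcal A\psi$. Apply Lemma 2 after Bob undoes the unitaries, with $\mathcal O$ the set of states that have weight more than $1-\delta/2$ on $\mathcal A\psi$. Hoeffding's inequality verifies its hypothesis. It follows that a real accepted opening $\hat x$ lies in the range of $\Pi_{\hat x}$, up to $o(1)$.

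So the accepting branches of the two executions agree. The abort branches then agree too, because the extra measurement does not act on the distinguisher's systems.

**Step 3: Commitment by Bob.** We reverse the direction by a blockwise version of the forced measurement of [8]; see also [10]. Let $v$ be a large multiple of 20, and let $\mathbb F=\mathbb F_{2^\mu}$.

Bob sends $2v$ blocks of $\mu$ qubits. Block $j$ encodes a uniform $z_j\in\mathbb F$ in a uniformly chosen basis $\theta_j$, computational or Hadamard. Alice measures it in a random basis $\hat\theta_j$, and commits to $\hat\theta_j$ and the outcome $\hat z_j$. Bob has her open a random half of the blocks, and checks that $\hat z_j=z_j$ whenever $\hat\theta_j=\theta_j$.

Renumber the other blocks as $1,\dots,v$. Bob picks a random polynomial $f$ of degree less than $0.9v$ whose values at $0.1v$ fixed points form his message. He announces $\theta_j$ and $y_j=z_j+f(\alpha_j)$, where $\alpha_1,\dots,\alpha_v$ are further distinct points. To open, he reveals $f$, and Alice checks it on the blocks with $\hat\theta_j=\theta_j$. The ratio of committed bits to message length is at most 40.

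*Corrupted Bob.* The simulator delays each measurement until the block is tested or $\theta_j$ is announced. It thus learns all the remaining $z_j$, and decodes $y+z$ within distance $0.05v$. Any other polynomial passes Alice's check with probability at most $2^{-0.05v}$.

*Corrupted Alice.* Equivalently, Bob sends halves of EPR pairs and measures his own halves later. Up to an error $2^{-\Omega(v)}$, passing the test confines his remaining halves to a subspace $\mathcal H_0$. This subspace is spanned by the $\hat\theta$-basis states that differ from $\hat z$ in at most $0.05v$ blocks. Indeed, the test commutes with the projector onto $\mathcal H_0$, so classical sampling applies. Up to a similar error, at least $0.4v$ blocks have $\theta_j\ne\hat\theta_j$.

For a fixed message, the vector $f(\alpha)$ is uniform on a coset of a code $C$ with dual distance greater than $0.8v$. The measurement operator for the announcement $y$, written in the basis $\theta$, is
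$$\frac1{|C|}\sum_f|y+f(\alpha)\rangle\langle y+f(\alpha)|=|\mathbb F|^{-v}\sum_{u\in C^\perp}\pm Z^u ,$$
where $Z^u$ is the Pauli phase operator labeled by $u$. For $u\ne0$, this operator shifts more than $0.2v$ blocks in the basis $\hat\theta$. Its compression to $\mathcal H_0$ therefore vanishes.

So $y$ is uniform and independent of the message. Moreover, the rescaled summands on the left form a measurement on $\mathcal H_0$. The simulator announces a uniform $y$. When it learns the message, it performs this measurement to obtain $f$.

Choose $v$ according to $\varepsilon$, and let $\mu\to\infty$. ∎

## Appendix B. Proof of Lemma 4

We use the standard construction of homomorphic commitments from codes [27]. The owner draws at most $b+Kr$ uniform *rows* of $2N$ bits. By (11), each $k_{j,i}$ is a fixed sum of rows.

Let $q=2Kt$, take $u\gg q$, and work over $\mathbb F_{2^\mu}$ with $\mu=\lceil2N/u\rceil$. Represent each row by the values, at $u$ fixed points, of a random polynomial of degree less than $2u$. For each of $4u$ further points, the owner commits to the values of all the polynomials there. The total length is $4u\mu(b+Kr)\le9(b+Kr)N$ for large $N$.

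To open a sum of rows, the owner reveals the sum of the corresponding polynomials. The verifier chooses $\lfloor u/q\rfloor$ random points, has these commitments opened, and checks consistency.

*Corrupted owner.* For each $(j,i)$, the simulator forms the corresponding sum of committed words. It defines $k_{j,i}$ by the unique polynomial within distance $u$ of this word, and arbitrarily if there is none. Any other polynomial disagrees with the word at more than $u$ points. The total error is therefore at most $q(3/4)^{\lfloor u/q\rfloor}$.

*Corrupted verifier.* At most $u$ points are ever opened. Consider any shift of the rows that leaves the opened sums unchanged. By linear interpolation, it extends to a shift of the polynomials that vanishes at the opened points and leaves the revealed polynomials unchanged. The verifier's view therefore depends on the rows only through the opened sums. The simulator samples each answer from its conditional distribution given these sums and the view so far. ∎
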